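\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\supp}{supp}

\title[Fundamental groups and curvature on two-forms]{Fundamental groups of manifolds with\\ positive curvature on two-forms}
\author{Claude}
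\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Fraser showed that the fundamental group of a compact manifold with positive isotropic curvature (PIC) and dimension at least five does not contain $\Z\oplus\Z$. Such groups have since been shown to be virtually free, mainly by means of the Ricci flow. In this paper we obtain virtual freeness from weaker curvature conditions and without compactness. We show that a compact manifold whose Weitzenb\"ock curvature on two-forms is nonnegative has virtually free fundamental group, unless its universal cover is the product of a compact manifold with a Euclidean space or a surface. We determine all the groups that occur. In even dimensions this curvature condition follows from PIC. We also show that every finitely generated subgroup of the fundamental group is virtually free for a complete even-dimensional manifold with uniformly PIC and Ricci curvature bounded below. In dimension four we need no Ricci bound, and only half of the PIC condition. The proofs use the Green operator on two-forms.
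\end{abstract}

\maketitle

\section{Introduction}

A basic question about any curvature condition is which fundamental groups it allows. For the Ricci curvature, which is the curvature term in the Bochner formula on one-forms, the answer for compact manifolds comes from the theorems of Myers and of Cheeger and Gromoll \cite{CG}. In this paper we answer the question for the curvature term on two-forms. Our starting point is the following theorem \cite{F}.

\begin{theorem}[Fraser]\label{thm:fraser}
If $M^n$, $n\ge5$, is compact and has positive isotropic curvature, then $\Z\oplus\Z$ is not a subgroup of $\pi_1(M)$.
\end{theorem}

All manifolds are connected and without boundary unless we say otherwise. For an orthonormal four-frame put
\[
I(e_1,e_2,e_3,e_4)=R_{1313}+R_{1414}+R_{2323}+R_{2424}-2R_{1234},
\]
where $R_{1212}$ is a sectional curvature. We write $\Delta=dd^*+d^*d$, also on functions. The \emph{Weitzenb\"ock curvature} $\cR$ is the symmetric endomorphism of $\Lambda^2=\Lambda^2T^*M$ for which $\Delta=\nabla^*\nabla+\cR$ on two-forms.

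\begin{definition}
$M$ has \emph{positive isotropic curvature} (PIC) if $I>0$ for all orthonormal four-frames, and \emph{uniformly PIC} if $I\ge\kappa$ for a constant $\kappa>0$. An oriented four-manifold is (\emph{uniformly}) \emph{half-PIC} if the corresponding inequality holds for the positively oriented frames.
\end{definition}

These notions are related by an observation of Micallef and Wang \cite{MW} and Seaman \cite{Se}. If $n=2m$, any two-form can be written at a point as $\omega=\sum\lambda_a\,e^{2a-1}\wedge e^{2a}$, and then
\[
\la\cR\omega,\omega\ra=\frac12\sum_{a<b}\big[(\lambda_a+\lambda_b)^2I^+_{ab}+(\lambda_a-\lambda_b)^2I^-_{ab}\big],
\qquad I^\pm_{ab}=I(e_{2a-1},e_{2a},e_{2b-1},\pm e_{2b}).
\]
Thus $I\ge\kappa$ implies $\cR\ge(m-1)\kappa$. In dimension four, half-PIC means that $\cR>0$ on the bundle $\Lambda^+$ of self-dual forms. Positivity of $\cR$ allows many more manifolds than PIC does. For instance, $S^3\times S^4\times S^1$ has $\cR>0$, and it has no PIC metric by the theorem of Micallef and Moore \cite{MM}. Half-PIC holds for every anti-self-dual metric of positive scalar curvature; see Richard and Seshadri \cite{RS} for more on this condition.

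Theorem \ref{thm:fraser} was a step towards the conjecture that the fundamental group of a compact PIC manifold is \emph{virtually free}, that is, has a free subgroup of finite index (see \cite{G1,F}). In dimension four the conjecture follows from the Ricci flow classification of Hamilton \cite{H} and Chen, Tang and Zhu \cite{CTZ}. Brendle \cite{B} classified compact PIC manifolds without nontrivial incompressible space forms for $n\ge12$. After work of Z.~Chen and of Cho, Brendle and Tsiamis \cite{BT} extended this to all dimensions. For the removal of the hypothesis on space forms see Huang \cite{Hu2}. Chow and Wang \cite{CW1} proved the conjecture for $n=5,6$ using minimal two-spheres. We therefore regard the compact PIC case as known.

Beyond that case much less is available. Huang \cite{Hu1,Hu3} classified open manifolds with uniformly PIC for $n=4$ and $n\ge12$, assuming bounded curvature and a positive injectivity radius. One might hope to avoid the Ricci flow by bounding the Urysohn width or the radius of stable minimal disks (compare \cite{G1,RW}), but Chow and Wang \cite{CW2} have shown that the conjectured bounds are false. Topological consequences of the positivity of $\cR$ were studied with the heat semigroup by Elworthy, Li and Rosenberg \cite{ER,ELR}. To our knowledge, virtual freeness has not been derived before from this condition or from half-PIC.

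Our main result for compact manifolds is the following.

\begin{theorem}\label{thm:compact}
Let $M$ be a compact Riemannian manifold with $\cR\ge0$. Then $\pi_1(M)$ is virtually free, or else the universal cover of $M$ is isometric to $\R^k\times N$ with $k\ge2$ or to $\Sigma\times N$ with $\Sigma$ a noncompact surface. Here $N$ is compact, and may be a point. In particular, $\pi_1(M)$ is virtually free if in addition $\cR>0$ at one point.
\end{theorem}

Nothing more can be said about the group if the dimension is left free.

\begin{corollary}\label{cor:groups}
A finitely generated group is the fundamental group of a compact manifold with $\cR>0$ if and only if it is virtually free. It is the fundamental group of a compact manifold with $\cR\ge0$ if and only if it is virtually free, virtually abelian, or virtually the fundamental group of a closed surface.
\end{corollary}

For noncompact manifolds we need neither an upper curvature bound nor a bound on the injectivity radius.

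\begin{theorem}\label{thm:complete}
Let $M$ be complete, with $\cR\ge\kappa>0$ and Ricci curvature bounded below. Then every finitely generated subgroup of $\pi_1(M)$ is virtually free. This applies in particular to complete even-dimensional manifolds with uniformly PIC and Ricci curvature bounded below.
\end{theorem}

In dimension four there is no auxiliary hypothesis at all.

\begin{theorem}\label{thm:four}
Let $M$ be a complete oriented four-manifold which is uniformly half-PIC. Then every finitely generated subgroup of $\pi_1(M)$ is virtually free.
\end{theorem}

Passing to the orientation cover, we get the same conclusion for every complete four-manifold with uniformly PIC. Another special case is that compact anti-self-dual four-manifolds of positive scalar curvature have virtually free fundamental groups.

One would like the conclusion of Theorem \ref{thm:four} for complete manifolds with uniformly PIC in every dimension. We fall short of this in two ways. For $n\ge6$ even we have not removed the lower Ricci bound. For $n$ odd our theorems hold for $\cR$, but we do not deduce anything from PIC, so we do not reprove Theorem \ref{thm:fraser} in odd dimensions.

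The idea of the proof is as follows. Take a geodesic of length $\ell$ in the universal cover, and cut off the differential of the distance from one endpoint outside a tube of fixed large radius. The resulting one-form is not closed, and we correct it using the Green operator on two-forms. The curvature hypothesis bounds this operator on $L^1$ and on $L^\infty$ at the same time. So the correction has total mass $O(\ell)$ and is small along the geodesic. We obtain a function which grows by about $\ell/2$ and has total variation $O(\ell)$. One of its level sets then cuts the Cayley graph in a bounded number of edges, and such cuts force the group to be virtually free.

Green operators were used to prove Myers-type theorems by X.-M.~Li \cite{Li}, and level sets of harmonic functions are the basis of Gromov's proof of Stallings' theorem (see \cite{Ka}). In dimension four we replace the Ricci bound by the descent argument of Schoen and Yau \cite{SY}, in its $\mu$-bubble form \cite{G2,CL,CMM}. The facts we need about the Green operator and about Cayley graphs are proved in two appendices.

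\section{Proof of Theorems \ref{thm:compact} and \ref{thm:complete}}\label{sec:main}

Let $X$ be a complete Riemannian manifold. For a subbundle $E\subset\Lambda^2$, let $\theta_E$ denote the orthogonal projection of a two-form $\theta$ to $E$. We call a parallel subbundle $E$ \emph{admissible} if $\cR$ preserves $E$, if $\cR\ge0$ on $E$, and if there is a parallel bundle map $A:T^*X\otimes E\to T^*X$ such that $D=A\circ\nabla$ satisfies
\begin{equation}\label{eq:D}
d^*\theta=D\theta_E\qquad\text{for every closed two-form }\theta .
\end{equation}

\begin{example}\label{ex:adm}
The following bundles are admissible as soon as $\cR\ge0$ on them.

(i) $E=\Lambda^2$, with $D=d^*$.

(ii) $E=\Lambda^+$ on an oriented four-manifold, with $D=2d^*$. Indeed, $d\theta=0$ gives $d^*\theta^-=d^*\theta^+$.

(iii) The orthogonal complement $E$ of the K\"ahler form $\omega_0$ on a K\"ahler manifold of complex dimension at least two. It is preserved by $\cR$ because $\cR\omega_0=0$. If $\theta=\theta_E+f\omega_0$ is closed, then $df\wedge\omega_0=-d\theta_E$. Since wedging with $\omega_0$ is injective on one-forms, $df$ is a parallel linear expression in $\nabla\theta_E$, and hence so is $d^*\theta$.
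\end{example}

Let $k_t$ be the heat kernel of $\Delta$ on an admissible bundle $E$. Using the operator norm on the fibres, put
\[
m_\eps(t)=\sup_{x\in X}\int_X|k_t(x,y)|\,e^{\eps\dist(x,y)}\,dy,
\qquad C_\eps=\int_0^\infty m_\eps(t)\,dt .
\]
Lemma \ref{lem:decay} gives conditions under which $C_\eps$ is finite.

For a group $\Gamma$ with finite generating set $S$, let $\cG$ be the Cayley graph. Its oriented edges are the pairs $(g,s)\in\Gamma\times S$, running from $g$ to $gs$, and $\Gamma$ acts freely on them. For $u:\Gamma\to\R$ we write $du(g,s)=u(gs)-u(g)$.

\begin{proposition}\label{prop:main}
Let $X$ be complete and simply connected with $\Ric\ge-K$. Suppose that $X$ has an admissible bundle $E$ with $C_\eps<\infty$ for some $\eps>0$. Then every finitely generated group $\Gamma$ acting properly and isometrically on $X$ is virtually free.
\end{proposition}

\begin{proof}
We verify the criterion of Lemma \ref{lem:cut}. Fix $o\in X$ and a smooth function $\psi\ge0$ with compact support in $B(o,1)$ and integral one. For $s\in S$ the function $s\psi-\psi$ has integral zero, so it equals $d^*c_s$ for a smooth compactly supported one-form $c_s$. Let $Q$ be a compact set containing the supports of all the $c_s$. By properness, the sets $gQ$, $g\in\Gamma$, have bounded overlap.

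Given $x,y\in\Gamma$, let $\sigma$ be a minimizing geodesic from $xo$ to $yo$, and let $\ell$ be its length. By properness, $\ell\to\infty$ as the word distance from $x$ to $y$ tends to infinity. Let $T_r$ be the open $r$-neighbourhood of $\sigma$, and let $\rho\ge3$ be a number to be chosen. Smoothing distance functions, we find a smooth function $\varphi$ with
\[
|d\varphi|\le2,\qquad|\varphi-\dist(xo,\cdot)|\le1,
\]
and a smooth $\chi:X\to[0,1]$ with compact support in $T_{\rho+1}$, equal to $1$ on $T_\rho$, with $|d\chi|\le2$. Set
\[
a=\chi\,d\varphi,\qquad\beta=da=d\chi\wedge d\varphi,\qquad\omega=\Delta^{-1}\beta_E,\qquad\eta=D\omega .
\]
Then $|a|\le2$, $|\beta|\le4$, and $\beta=0$ on $T_\rho$. By Lemma \ref{lem:green} we have $d\eta=\beta$, $d^*\eta=0$, and
\begin{equation}\label{eq:omega}
\|\omega\|_\infty\le4C_\eps,\qquad\|\omega\|_1\le4C_\eps\vol(T_{\rho+1}),\qquad
\sup_{T_3}|\omega|\le4C_\eps e^{-\eps(\rho-3)} .
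\end{equation}
As $X$ is simply connected, $a-\eta=dv$ for a smooth function $v$.

We first show that $\eta$ is small near $\sigma$. Let $z\in T_1$. On $B(z,2)$ the form $\eta$ is closed and coclosed, so Bochner's formula gives $\Delta|\eta|^2\le2K|\eta|^2$. The mean value inequality under a lower Ricci bound \cite[Chapter 14]{L} then yields
\[
|\eta(z)|^2\le\frac{C(n,K)}{\vol B(z,1)}\int_{B(z,1)}|\eta|^2 .
\]
On $B(z,2)$ we also have $\nabla^*\nabla\omega+\cR\omega=0$, with $\cR\ge0$ on $E$. Pairing this equation with $\omega$ times the square of a Lipschitz cutoff gives
\[
\int_{B(z,1)}|\nabla\omega|^2\le4\int_{B(z,2)}|\omega|^2 .
\]
Now $|\eta|\le|A||\nabla\omega|$, and $|A|$ is constant. So the Bishop--Gromov inequality and \eqref{eq:omega} give $|\eta(z)|\le Ce^{-\eps\rho}$, with $C$ independent of $x$, $y$, $z$ and $\rho$. We now fix $\rho$ so that $|\eta|\le\frac12$ on $T_1$. Then
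\begin{equation}\label{eq:v}
|dv|\le\tfrac52\ \text{ on }T_1,\qquad v(yo)-v(xo)\ge\tfrac\ell2-2 .
\end{equation}

Next we transfer $v$ to the group by setting $u(g)=\int_Xv\cdot g\psi$. By \eqref{eq:v}, $u(y)-u(x)\ge\frac\ell2-7$. Integrating by parts,
\[
du(g,s)=\int_X\la dv,gc_s\ra=\int_X\la a,gc_s\ra-\int_X\la\omega,D^*(gc_s)\ra .
\]
Since $A$ is parallel, $|D^*c|\le C|\nabla c|$ for every one-form $c$. Therefore
\[
|du(g,s)|\le C\int_{gQ}(|a|+|\omega|).
\]
This shows that $\|du\|_\infty\le C$, and by bounded overlap that $\|du\|_1\le C\vol(T_{\rho+1})$. The tube $T_{\rho+1}$ is covered by at most $\ell+1$ balls of radius $\rho+2$, so Bishop's inequality gives $\|du\|_1\le C(\ell+1)$. None of the constants depends on $x$ or $y$, and Lemma \ref{lem:cut} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:complete}]
Apply Lemma \ref{lem:decay}(b) and Proposition \ref{prop:main} to the universal cover, with $E=\Lambda^2$.
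\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:compact}]
Let $\Gamma=\pi_1(M)$, which we may assume is infinite. If $\Ric\ge0$, then by \cite{CG} the universal cover $\tilde M$ is $\R^k\times N$ with $N$ compact, and $\Gamma$ is virtually $\Z^k$. For $k=1$ this group is virtually free.

Otherwise $\tilde M=X\times N$, where $X$ is an irreducible de Rham factor having a unit vector $e$ with $\Ric(e,e)=-\mu<0$. For every unit vector $e'$ tangent to $N$,
\[
0\le\la\cR(e\wedge e'),e\wedge e'\ra=\Ric(e,e)+\Ric(e',e') .
\]
So $\Ric_N\ge\mu$, and $N$ is compact by Myers' theorem. Hence $X$ is the only noncompact de Rham factor, and $\Gamma$ preserves the splitting. It acts on $X$ isometrically, properly and cocompactly. If $\dim X=2$ we are done.

Suppose that $\dim X\ge3$. Note that $X$ also has $\cR\ge0$. By irreducibility, the parallel endomorphisms of $TX$ form one of the algebras $\R$, $\mathbb C$, $\mathbb H$, and the skew ones are its imaginary part. The case $\mathbb H$ cannot occur, because hyperk\"ahler manifolds are Ricci-flat. In the case $\R$ we take $E=\Lambda^2$. In the case $\mathbb C$ the manifold $X$ is K\"ahler, and we take $E$ as in Example \ref{ex:adm}(iii). In both cases $E$ is admissible, is invariant under $\Gamma$, and has no nonzero parallel section. By Lemma \ref{lem:decay}(c) and Proposition \ref{prop:main}, $\Gamma$ is virtually free.

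Finally, both exceptional products carry a nonzero parallel two-form. It lies in the kernel of $\cR$ at every point, which proves the last assertion.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:groups}]
For necessity, only the case $\dim X=2$ of the last proof needs comment. By uniformization, $\Gamma$ then acts properly and cocompactly by isometries of the Euclidean or hyperbolic plane. So a subgroup of finite index is a finite central extension of the fundamental group of a closed oriented surface of positive genus. The extension class dies in a finite cover of the surface, and $\Gamma$ is virtually a surface group.

For sufficiency, let $F$ be a torsion-free normal subgroup of finite index in $\Gamma$. Suppose that $\Gamma$ acts properly, cocompactly and isometrically on a simply connected manifold $W$ with $\cR\ge0$. Embed $\Gamma/F$ in some $SU(l)$, $l\ge2$, which we give a bi-invariant metric. Point stabilizers in $W$ are finite, so they inject into $\Gamma/F$, and $\Gamma$ acts freely on $W\times SU(l)$.

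On $SU(l)$ the operator $\cR$ is a positive multiple of the Casimir operator of $\Lambda^2\mathfrak{su}(l)$. This representation has no trivial summand, so $\cR>0$ there. On mixed two-forms of the product, $\cR=\Ric\otimes1+1\otimes\Ric$, which is positive once $SU(l)$ is scaled down. So the compact manifold $(W\times SU(l))/\Gamma$ has fundamental group $\Gamma$ and $\cR\ge0$, and it has $\cR>0$ if $W$ does. For virtually abelian groups we take $W=\R^k$. For groups that are virtually hyperbolic surface groups we take the hyperbolic plane, using \cite{Ke}.

It remains to find $W$ with $\cR>0$ when $\Gamma$ is virtually free. We use an equivariant version of the connected sum of \cite{MW}. For the metric $dr^2+f^2g_{S^{m-1}}$, with $m\ge4$, the eigenvalues of $\cR$ are
\[
(m-2)(K_1+K_2)\quad\text{and}\quad2\big(K_1+(m-3)K_2\big),\qquad K_1=-\frac{f''}f,\quad K_2=\frac{1-f'^2}{f^2}.
\]
Choose a smooth function $w$ on $[\frac18,\frac12]$ with $w'>0$, such that $w(t)=t^4$ near $\frac12$, $w(\frac18)=\frac1{64}$, $w'(\frac18)<\frac14$, and $w(t)<t^2$ for $t>\frac18$. Continue $f=\sin r$ backwards from $r=\pi/6$ by the equation $f'^2=1-w(f)/f^2$. Then $K_2=w(f)/f^4>0$ and $K_1+K_2=w'(f)/2f^3>0$. The solution reaches $\frac18$ at a finite value of $r$ and extends smoothly by reflection. Thus a cap of radius $\pi/6$ in the unit sphere can be replaced by a rotationally symmetric neck with $\cR>0$, and two such necks glue smoothly.

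By \cite{KPS}, $\Gamma$ acts on a locally finite tree $T$ without inversions, with finite stabilizers and finite quotient. The subgroup $F$ acts freely. Let $V$ be the orthogonal sum of $\R^5$ and a space with an orthonormal basis indexed by the $F$-orbits of oriented edges. Write $b_e$ for the basis vector of the edge $e$. The group $\Gamma$ permutes this basis, and commutes with the isometry $\tau$ which fixes $\R^5$ and exchanges $b_e$ with $b_{\bar e}$, where $\bar e$ is the reversed edge.

For each vertex take a copy of the unit sphere of $V$. Insert a neck at $b_e$ for each edge $e$ leaving that vertex; these vectors are distinct because $F$ acts freely. Glue the neck of $e$ to that of $\bar e$ by $\tau$. The result is the required manifold $W$.
\end{proof}

\section{Proof of Theorem \ref{thm:four}}\label{sec:four}

Suppose that $\cR\ge\kappa>0$ on $\Lambda^+$. After passing to a cover we may assume that $\Gamma=\pi_1(M)$ is finitely generated, and we must show that it is virtually free. Let $\pi:X\to M$ be the universal cover. We use $E=\Lambda^+$, for which $C_0\le1/\kappa$ by Lemma \ref{lem:decay}(a).

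Map $\cG$ equivariantly to $X$, sending $g$ to $go$ and the edges to smooth paths. Let $Q\subset X$ be a compact set whose interior contains the edges $(1,s)$. By interior elliptic estimates, there is a constant $C$ such that every section $\omega$ of $\Lambda^+$ satisfies
\begin{equation}\label{eq:edge}
\Big|\int_{(g,s)}D\omega\Big|\le C\int_{gQ}|\omega|\qquad\text{if }\Delta\omega=0\text{ on }gQ .
\end{equation}

\subsection*{Step 1: An exhaustion}
The scalar curvature $s_M$ is the trace of $\cR$ on $\Lambda^+$, so $s_M\ge3\kappa$. We use the $\mu$-bubble construction (\cite[Section 3]{CL}, \cite[Proposition 3.1]{CMM} and its proof). It shows that every compact subset of $M$ lies in the interior of a compact smooth domain $\Omega$, whose boundary $Y$ satisfies
\begin{equation}\label{eq:bubble}
\int_Y\big(2|\nabla f|^2+s_Yf^2\big)\ge\kappa\int_Yf^2\qquad\text{for all }f\in C^\infty(Y).
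\end{equation}
Indeed, one obtains $Y$ as a stable hypersurface of prescribed mean curvature $h$, where $s_M+h^2-2|\nabla h|\ge\kappa$, and \eqref{eq:bubble} is its stability inequality combined with the Gauss equation. If $M$ is compact we take $\Omega=M$.

By \eqref{eq:bubble} the conformal Laplacian of $Y$ is positive, so $Y$ carries a metric of positive scalar curvature. By Perelman's theorem \cite{P}, each component of $Y$ is a connected sum of spherical space forms and copies of $S^2\times S^1$. In particular its fundamental group is virtually free.

We claim that $\pi_2$ of each component is generated, as a module over $\pi_1$, by immersed spheres of area at most $8\pi/\kappa$. Let $U=e^w$ be a positive first eigenfunction for \eqref{eq:bubble} on the component, so that $2\Delta U+s_YU\ge\kappa U$. By Sacks--Uhlenbeck \cite{SU} and Meeks--Yau \cite{MY}, the module $\pi_2$ is generated by immersed spheres which have least area in their homotopy classes for the metric $Ug_Y$. Such a sphere $\Sigma$ is stable for the functional $\int U\,dA$. Its mean curvature is $H=-\partial_\nu w$, and
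\[
\int_\Sigma e^w\Big[|\nabla f|^2-\big(|\mathrm{II}|^2+\Ric_Y(\nu,\nu)-\nabla^2w(\nu,\nu)\big)f^2\Big]\ge0
\]
for all $f$. We take $f=e^{-w/2}$ and substitute
\begin{align*}
|\mathrm{II}|^2+\Ric_Y(\nu,\nu)&=\tfrac12\big(s_Y+|\mathrm{II}|^2+H^2\big)-K_\Sigma,\\
\nabla^2w(\nu,\nu)&=-U^{-1}\Delta_YU-|\nabla^\Sigma w|^2+\Delta_\Sigma w .
\end{align*}
This gives
\[
4\pi=\int_\Sigma K_\Sigma\ge\int_\Sigma\big(\tfrac12s_Y+U^{-1}\Delta_YU\big)\ge\frac\kappa2\operatorname{Area}(\Sigma),
\]
which proves the claim. We write $\tilde\Omega=\pi^{-1}(\Omega)$ and $\tilde Y=\pi^{-1}(Y)$.

\subsection*{Step 2: Choice of $\Omega$}
We show that, for $\Omega$ large enough, \emph{every closed path in $\cG$ is null-homologous over $\R$ in $\tilde\Omega$}.

By \eqref{eq:edge} and the bounded overlap of the sets $gQ$, there is an integer $N$ with the following property. If $\omega$ is a section of $\Lambda^+$ with $\Delta\omega=0$ on $\Gamma Q$ and $\|\omega\|_1\le16\pi/\kappa^2$, then $\sum_e|\int_eD\omega|\le N$, where the sum is over all edges. Let $L$ be the number given by Lemma \ref{lem:short} for this $N$. Span each of the finitely many closed paths of length at most $L$ based at $1$ by a disk in $X$. Choose $\Omega$ so that its interior contains $\pi(Q)$ and the projections of these disks.

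Suppose that a closed path $c$ is not null-homologous in $\tilde\Omega$. Span it by a disk $\Theta$ in $X$ transverse to $\tilde Y$. The intersection of $\Theta$ with $\tilde Y$ is a one-cycle $c'$, which up to sign is homologous to $c$ in $\tilde\Omega$. So $c'\ne0$ in $H_1(\tilde Y;\R)$.

The manifold $Y$ is cut by finitely many disjoint spheres into pieces with finite fundamental group, and the lifted spheres cut $\tilde Y$ in the same way. By the Mayer--Vietoris sequence, $H_1(\tilde Y;\R)$ is the first homology of the dual graph. Hence $c'$ has nonzero intersection number with one of the lifted spheres. The lifts of the spheres from Step 1 generate $\pi_2$ of each component of $\tilde Y$ as an abelian group. So one of them, say $\Sigma$, also has $\Sigma\cdot c'\ne0$. In $X$ we then have $\Sigma\cdot\Theta\ne0$. Moreover $\Sigma\cdot\Sigma=0$, because $\Sigma$ can be pushed off the two-sided hypersurface $\tilde Y$.

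Push forward a Thom form of the normal bundle of $\Sigma$ by the exponential map. If its support is thin enough, we get a closed compactly supported two-form $\beta$, Poincar\'e dual to $\Sigma$, with
\[
\|\beta\|_1\le2\operatorname{Area}(\Sigma)\le16\pi/\kappa,\qquad\int_X\beta\wedge\beta=0,
\]
which vanishes on $\Gamma Q$ and on all translates of the chosen disks. By Lemma \ref{lem:green}, the form $\omega=\Delta^{-1}\beta^+$ satisfies $\|\omega\|_1\le16\pi/\kappa^2$ and $dD\omega=\beta$.

Consider the cochain $\xi(e)=\int_eD\omega$. It has $\|\xi\|_1\le N$. By Stokes' theorem, its period on a closed path is, up to sign, the intersection number of $\Sigma$ with a spanning disk. So the periods are integers, they vanish on closed paths of length at most $L$, and the period on $c$ is nonzero. This contradicts Lemma \ref{lem:short}(b). From now on $\Omega$ is fixed.

\subsection*{Step 3: One-forms attached to the edges}
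Let $\cC_0$ and $\cC_1$ be the spaces of finite real $0$-chains and $1$-chains of $\cG$. Let $\mathcal Z$ be the kernel of $\partial:\cC_1\to\cC_0$. The image of $\partial$ consists of the chains with coefficient sum zero. A smooth map or form with values in these spaces is understood to take values locally in a finite-dimensional subspace. Using a partition of unity on $M$, choose a smooth equivariant map $p:X\to\cC_0$ with coefficient sum one and with $p(o)=[1]$, the identity vertex.

We claim that \emph{there is an equivariant $\cC_1$-valued one-form $\alpha$ on $X$ which satisfies $\partial\alpha=dp$ and is closed near $\tilde Y$}.

Let $O\subset M$ be a connected open set whose fundamental group $\Pi$ is virtually free. Let $j:\hat O\to X$ be a lift of its universal covering map, and let $\Pi$ act on chains through the corresponding homomorphism $\Pi\to\Gamma$. We have $H^2(\Pi;\mathcal Z)=0$. Indeed, this holds for a free subgroup of finite index, and restriction to that subgroup is injective since $\mathcal Z$ is a real vector space. Hence the cocycle $\lambda\mapsto\lambda[1]-[1]$ lifts to a cocycle $c:\Pi\to\cC_1$. We look for a smooth map $q:\hat O\to\cC_1$ with
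\[
\partial q=p\circ j-[1],\qquad q(\lambda z)=\lambda q(z)+c(\lambda)\quad(\lambda\in\Pi).
\]
Over a small ball in $O$ such a map exists: define it on one sheet by a linear right inverse of $\partial$, and extend it by the second equation. Both equations are affine, so a partition of unity on $O$ gives a global solution. Then $dq$ is $\Pi$-equivariant. It induces a \emph{closed} $\Gamma$-equivariant form $\alpha_O$ on $\pi^{-1}(O)$ with $\partial\alpha_O=dp$.

Now cover $M$ by disjoint collars of the components of $Y$ and by balls disjoint from $Y$. Patch the forms $\alpha_O$ with a subordinate partition of unity. Near $Y$ only the collars contribute, and the claim follows.

Write $\alpha=\sum_e\alpha_e\,e$, so that $\alpha_{ge}=g\alpha_e$. Since $\Omega$ is compact and $\Gamma$ acts freely on the edges, each $\alpha_e|_{\tilde\Omega}$ has compact support. Let $\beta_e$ equal $d\alpha_e$ on $\tilde\Omega$ and zero elsewhere. This form is smooth, closed and compactly supported. It vanishes near $\tilde Y$, so
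\[
\int_X\beta_e\wedge\beta_e=\int_{\tilde\Omega}d(\alpha_e\wedge\beta_e)=0 .
\]
By Lemma \ref{lem:green}, $\omega_e=\Delta^{-1}\beta_e^+$ is integrable, and $\eta_e=D\omega_e$ satisfies $d\eta_e=\beta_e$.

\subsection*{Step 4: The functions on $\Gamma$}
For edges $e$ and $f$ define
\[
B(e,f)=\int_f(\alpha_e-\eta_e).
\]
The form $\alpha_e-\eta_e$ is closed on $\tilde\Omega$, so $B(e,\cdot)$ is a coboundary by Step 2. Also $B(ge,gf)=B(e,f)$. For fixed $e$, all but finitely many of the sets $gQ$ miss the support of $\alpha_e|_{\tilde\Omega}$. So \eqref{eq:edge} and $\omega_e\in L^1$ give $\sum_f|B(e,f)|<\infty$. There are only finitely many orbits of edges, and therefore there are constants $b$ and $\rho$ such that all row and column sums satisfy
\begin{equation}\label{eq:B}
\sum_f|B(e,f)|\le b,\qquad\sum_e|B(e,f)|\le b,\qquad\sum_{e:\,\dist(e,f)>\rho}|B(e,f)|\le\frac12 .
\end{equation}

If $\varphi:\Gamma\to\R$ has finite support, then $\partial\alpha=dp$ gives $\sum_ed\varphi(e)\alpha_e=d\la\varphi,p\ra$. Hence $\sum_ed\varphi(e)\beta_e=0$, and by linearity $\sum_ed\varphi(e)\eta_e=0$. Since $\la\varphi,p(go)\ra=\varphi(g)$, we obtain
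\begin{equation}\label{eq:repro}
\sum_ed\varphi(e)B(e,f)=d\varphi(f).
\end{equation}
The identity also holds when $\varphi$ is the word distance from a vertex $x$. To see this, apply it to the $1$-Lipschitz functions $\min(\varphi,(i-\varphi)_+)$, let $i\to\infty$, and use \eqref{eq:B}.

Now let $\sigma$ be a geodesic of $\cG$ from $x$ to $y$, of length $\ell$. Let $\mathcal T$ be the set of edges within distance $\rho$ of $\sigma$; it has at most $C(\ell+1)$ elements. With $\varphi$ the word distance from $x$, choose $u:\Gamma\to\R$ such that
\[
du=\sum_{e\in\mathcal T}d\varphi(e)B(e,\cdot).
\]
By \eqref{eq:B}, $\|du\|_\infty\le b$ and $\|du\|_1\le bC(\ell+1)$. By \eqref{eq:B} and \eqref{eq:repro}, $|du-d\varphi|\le\frac12$ on the edges of $\sigma$, so $u(y)-u(x)\ge\ell/2$. Lemma \ref{lem:cut} shows that $\Gamma$ is virtually free. This completes the proof of Theorem \ref{thm:four}. \qed

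\section{Appendix: The Green operator}

Here $X$ is complete and $E$ is admissible. We recall that $\Delta$ is essentially self-adjoint on compactly supported forms, that its resolvents preserve closed $L^2$ forms, and that $L^2$ harmonic forms are closed and coclosed.

\begin{lemma}\label{lem:decay}
\textup{(a)} If $\cR\ge\kappa>0$ on $E$, then $C_0\le1/\kappa$.

\textup{(b)} If in addition $\Ric\ge-K$, then $C_\eps<\infty$ for some $\eps>0$.

\textup{(c)} The conclusion of \textup{(b)} also holds if a group of isometries preserving $E$ acts cocompactly on $X$, and $E$ has no nonzero parallel section.
\end{lemma}

\begin{proof}
Let $p_t$ be the minimal heat kernel on functions, so that $\int p_t(x,y)\,dy\le1$. If $\cR\ge\kappa\ge0$ on $E$, then semigroup domination \cite{HSU} gives $|k_t|\le e^{-\kappa t}p_t$. This proves (a).

Suppose that $\Ric\ge-K$. Put $r=\dist(x,\cdot)$ and $w=\cosh(\eps r)$, where $0<\eps\le1$. By the Laplacian comparison theorem, $-\Delta w\le c\eps w$ in the sense of distributions, with $c=c(n,K)$. So $e^{c\eps t}w$ is a positive supersolution of the heat equation, and the minimality of $p_t$ gives
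\begin{equation}\label{eq:moment}
\int_Xp_t(x,y)e^{\eps r(y)}\,dy\le2e^{c\eps t}.
\end{equation}
Taking $c\eps<\kappa$ proves (b).

For (c), we first show that $|k_1(x,y)|<p_1(x,y)$ for all $x$ and $y$. If not, there is a unit vector $\xi\in E_y$ such that $\theta_t=k_t(\cdot,y)\xi$ has $|\theta_1(x)|=p_1(x,y)$. By Kato's inequality, $p_t(\cdot,y)-|\theta_t|$ is a nonnegative supersolution of the heat equation. By the strong maximum principle it vanishes for $0<t\le1$. Then $|\theta_t|$ is positive and solves the heat equation, and Bochner's formula forces $|\nabla\theta_t|=|\nabla|\theta_t||$. This means that $\theta_t/|\theta_t|$ is parallel, a contradiction.

By cocompactness there is now a $\delta>0$ with $\int_{B(x,1)}(p_1-|k_1|)(x,y)\,dy\ge2\delta$ for all $x$. Hence $m_0(1)\le1-2\delta$. Cocompactness also bounds the Ricci curvature, so \eqref{eq:moment} is available. Since $e^{\eps r}\le1+\eps e^r$, it gives $m_\eps(1)\le1-2\delta+2\eps e^c$, which is at most $1-\delta$ for small $\eps$. The function $m_\eps$ is bounded on $(0,1]$ by \eqref{eq:moment}. It is submultiplicative by the semigroup property and the triangle inequality. So it decays exponentially.
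\end{proof}

\begin{lemma}\label{lem:green}
Suppose that $C_\eps<\infty$ for some $\eps\ge0$. Then $\Delta$ is invertible on $L^2(E)$. Let $\beta$ be a smooth closed two-form with compact support, and put $\omega=\Delta^{-1}\beta_E$ and $\eta=D\omega$. These forms are smooth, $d^*\eta=0$, and
\[
\|\omega\|_1\le C_\eps\|\beta\|_1,\qquad|\omega(z)|\le C_\eps\|\beta\|_\infty\,e^{-\eps\dist(z,\supp\beta)} .
\]
Moreover $d\eta=\beta$ in each of the following cases:
\begin{enumerate}
\item[(i)] $\beta=da$ with $a$ compactly supported;
\item[(ii)] $\dim X=4$, $E=\Lambda^+$ and $\int_X\beta\wedge\beta=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $|k_t|$ is symmetric, $e^{-t\Delta}$ has norm at most $m_0(t)$ on $L^1(E)$, $L^2(E)$ and $L^\infty(E)$. So $\Delta^{-1}=\int_0^\infty e^{-t\Delta}dt$ exists on $L^2(E)$, and the two estimates follow from the definition of $C_\eps$. Smoothness is elliptic regularity.

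For $\lambda>0$, the two-form $\theta_\lambda=(\Delta+\lambda)^{-1}\beta$ is closed. Its projection $(\theta_\lambda)_E=(\Delta+\lambda)^{-1}\beta_E$ converges to $\omega$ in the graph norm of $\Delta$ as $\lambda\to0$. Because $\cR\ge0$ on $E$, we have $\|\nabla\theta\|_2^2\le\la\Delta\theta,\theta\ra$ for sections $\theta$ of $E$ in the domain of $\Delta$. So by \eqref{eq:D},
\[
d^*\theta_\lambda=D(\theta_\lambda)_E\longrightarrow\eta\quad\text{in }L^2 .
\]
Thus $\eta\in L^2$ and $d^*\eta=0$. By the spectral theorem, $dd^*\theta_\lambda=\beta-\lambda\theta_\lambda$ converges to $\beta-h$, where $h$ is the projection of $\beta$ to the $L^2$ harmonic forms. Hence $d\eta=\beta-h$.

In case (i), $\beta$ is orthogonal to all coclosed forms, so $h=0$. In case (ii), $h^+=0$ because $\Delta$ is injective on $L^2(\Lambda^+)$. The form $\eta\wedge(\beta+h)$ and its exterior derivative are integrable, and $X$ is complete, so Stokes' theorem applies to it:
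\[
0=\int_X(\beta-h)\wedge(\beta+h)=-\int_Xh\wedge h=\|h\|_2^2 .\qedhere
\]
\end{proof}

\section{Appendix: Cuts in Cayley graphs}

A \emph{cochain} on $\cG$ is a real function on the oriented edges $\Gamma\times S$. Its \emph{period} on a closed path is its signed sum along the path. A cochain is a coboundary $du$ exactly when all its periods vanish. The first lemma is a variant of the finiteness of small tight cuts, due to Thomassen and Woess \cite{TW}.

\begin{lemma}\label{lem:short}
For every integer $N\ge0$ there is an $L$ with the following property. Let $\xi$ be a cochain with $\|\xi\|_1\le N$ whose periods vanish on all closed paths of length at most $L$.

\textup{(a)} If $\xi$ is integer-valued, it is a finite sum of coboundaries, each supported in a subset of $\supp\xi$ of diameter at most $L$.

\textup{(b)} If $\xi$ has integer periods, it is a coboundary.
\end{lemma}

\begin{proof}
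We prove (a) by induction on $N$, the case $N=0$ being trivial. If it fails for $N$, let $\xi_j$ be a counterexample with $L=j$. After translating, we may assume that $\xi_j$ is nonzero on an edge $(1,s)$. A subsequence converges pointwise to an integer cochain $\xi\ne0$ with $\|\xi\|_1\le N$. This limit has finite support. All its periods vanish, so it is a coboundary.

For large $j$ we have $\xi_j=\xi$ on $\supp\xi$. So $\xi_j-\xi$ is supported in $\supp\xi_j$ and has norm at most $N-1$, and its periods vanish on closed paths of length at most $j$. The induction hypothesis decomposes $\xi_j-\xi$. For large $j$ this decomposes $\xi_j$ as required, a contradiction.

For (b), choose $u$ such that $\xi-du$ is integer-valued. For $t\in[0,1)$ put $\xi_t=\xi-du+d\lfloor u+t\rfloor$. On an edge $e$ starting at $g$,
\[
\xi_t(e)=\lfloor u(g)+t+\xi(e)\rfloor-\lfloor u(g)+t\rfloor ,
\]
so $\int_0^1|\xi_t(e)|\,dt=|\xi(e)|$. Hence $\|\xi_t\|_1\le N$ for some $t$. This integer cochain has the same periods as $\xi$, and (a) applies to it.
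\end{proof}

\begin{lemma}\label{lem:cut}
Let $\ell:\Gamma\times\Gamma\to[0,\infty)$ be a function such that $\ell(x,y)\to\infty$ as the word distance from $x$ to $y$ tends to infinity. Suppose that there is a constant $C>0$ such that for all $x,y\in\Gamma$ some $u:\Gamma\to\R$ satisfies
\[
\|du\|_\infty\le C,\qquad\|du\|_1\le C\big(\ell(x,y)+1\big),\qquad u(y)-u(x)\ge\tfrac12\ell(x,y)-C .
\]
Then $\Gamma$ is virtually free.
\end{lemma}

\begin{proof}
Let $L$ be an integer given by Lemma \ref{lem:short} for some $N\ge4C$, and put $r=L+2$. Choose an integer $T$ so large that $\frac12\ell-C-2Cr\ge\frac14(\ell+1)$, where $\ell=\ell(x,y)$, whenever $x$ and $y$ have word distance $T$.

For such $x$ and $y$, the interval $J=(u(x)+Cr,\,u(y)-Cr)$ has length at least $\frac14(\ell+1)$. By the coarea formula,
\[
\int_J\|d\mathbf 1_{\{u>t\}}\|_1\,dt\le\|du\|_1\le C(\ell+1).
\]
So for some $t\in J$, the cochain $\xi=d\mathbf 1_{\{u>t\}}$ has norm at most $N$. Now $u<t$ on the closed ball of radius $r$ about $x$, and $u>t$ on the one about $y$. Hence $\supp\xi$ has distance at least $r$ from both points. The sum of $\xi$ along a path from $x$ to $y$ is $1$. By Lemma \ref{lem:short}(a), there is therefore a function $w$ with $w(x)\ne w(y)$, such that $\supp dw\subset\supp\xi$ has diameter at most $L$.

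Now let $[p,q]$ be a geodesic of $\cG$ between two vertices, of length at least $T$, with midpoint $z$. Choose vertices $x$ and $y$ on it at distance $T$, with $z\in[x,y]$ and with $x$ the one nearer to $p$. The support of $dw$ contains an edge of $[x,y]$. This edge has distance at least $r>L$ from $[p,x]$ and from $[y,q]$, so $dw$ vanishes on those two segments. Hence $w(p)\ne w(q)$. Every path from $p$ to $q$ must therefore cross $\supp dw$, and so comes within distance $T+L$ of $z$. For shorter geodesics this last assertion is trivial.

Manning's bottleneck criterion \cite[Theorem 4.6]{Ma} states that a geodesic space is quasi-isometric to a tree if every path between two points passes uniformly close to a midpoint of those points. So $\cG$ is quasi-isometric to a tree. A finitely generated group with this property is virtually free, by the theorems of Stallings and Dunwoody; see \cite{An}.
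\end{proof}

\end{document}
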